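# Fully packed webs and a higher rank Cardy formula at the Razumov–Stroganov point

Claude

*Autonomous unpublished manuscript*

We prove an analogue of Cardy's formula for random $U_q(\mathfrak{sl}(k))$ webs at $q=e^{i\pi/(k+1)}$, for every $k$. The webs are complements of dimer coverings of the honeycomb lattice, with boundary conditions of Temperleyan type and $k+2$ legs. Their connection probabilities are computed exactly in finite size, and are shown to converge to explicit conformally invariant integrals. In particular, the crossing probability is linear in an isosceles triangle with base angles $\pi/(k+1)$, and the boundary exponent $1/3$ of percolation becomes $1/(k+1)$.

## 1. Introduction

The O(1) loop model is known for two quite different reasons. Its groundstate counts fully packed loop configurations, as conjectured by Razumov and Stroganov [1] and proved by Cantini and Sportiello [2]. Its loops are also the interfaces of critical percolation, whose crossing probabilities were predicted by Cardy [3] to be conformally invariant. Smirnov [4] proved this prediction for site percolation on the triangular lattice.

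The combinatorial side has a counterpart in higher rank. Di Francesco and Zinn-Justin [5] found sum rules of Razumov–Stroganov type for the $A_{k-1}$ interaction-round-a-face (IRF) models at $\tau=2\cos\frac{\pi}{k+1}$, and Di Francesco [6] extended them to open boundaries. This point is singled out by a positive covector $v$ on which all Hecke generators act as $\tau$. As observed in [6], the covector turns the model into a random process. There is thus a natural candidate for percolation in each rank, and we ask here whether it has a Cardy formula.

In higher rank, loops are replaced by webs [7,8]. Lafay, Gainutdinov and Jacobsen [9] introduced lattice models of webs, and gave numerical and Coulomb gas evidence for their conformal invariance. To our knowledge, rigorous results for $k\geq3$ are confined to the undeformed case $q=\pm1$. There Kenyon and Shi [10] computed the connection probabilities of the triple dimer model. Lafay, Le and Roussillon [11] expressed the limits through $W_3$ conformal blocks at central charge $c=2$, and conjectured a similar picture for other values of $c$. The Razumov–Stroganov point corresponds to $c=0$.

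In the present paper we treat this point in all ranks. In Sect. 2 we define a model of fully packed webs, weighted by the covector $v$. For $k=2$ it is the fully packed loop model on the honeycomb lattice [12], with loop weight 1. We show that a planar web with $k+1$ incoming legs and one outgoing leg is a convex combination of $k$ trees $T_1,\dots,T_k$, so that the model produces a random tree $T_J$. In Sect. 3 we compute the law of $J$ exactly in finite size.

Our main result, proved in Sect. 4.1, is the scaling limit of this law. Map the limiting domain conformally onto the upper half-plane, sending the outgoing leg to $\infty$ and the incoming ones to $x_1\le\dots\le x_{k+1}$. Then

$$
\mathbb P(J=j)\ \longrightarrow\ \frac1\pi\,\sin\frac{\pi j}{k+1}\int_{x_j}^{x_{j+1}}\prod_{r=1}^{k+1}|t-x_r|^{-\frac1{k+1}}\,dt .
\tag{1.1}
$$

Fusing $k-1$ of the legs leaves four legs of alternating orientations, which can be paired in two ways. The probability of one pairing tends to

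$$
\frac{\Gamma\big(\frac2{k+1}\big)}{\Gamma\big(\frac1{k+1}\big)^2}\int_0^\xi\big(t(1-t)\big)^{-\frac{k}{k+1}}\,dt ,
\tag{1.2}
$$

where $\xi$ is the cross-ratio (Sect. 4.2). For $k=2$ this is Cardy's function, and each $k\ge3$ gives a different one.

Two limitations should be stated. Our model is made of the Hecke tiles of [6], but also contains lines of vacancies, so we do not prove (1.1) for the IRF model itself. Moreover, our boundary conditions exclude domains whose boundary spirals too much. All convex domains are allowed, with arbitrary marked points.

Several ingredients are adapted from earlier work. We use an observable with a moving endpoint, as in Khristoforov and Smirnov [13]; it is a quantum group current in the sense of [14]. We sum its local relation over the domain as Duminil-Copin and Smirnov do [15], and our boundary conditions play the role of Kenyon's Temperleyan ones [16]. The resulting linear problem is of the kind met in Tutte's dissections of triangles, T-graphs and t-embeddings [17].

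## 2. Fully packed webs

### 2.1. Webs and the covector

Throughout, $k\geq 2$ and

$$
N=k+1,\qquad \gamma=\frac\pi N,\qquad q=e^{i\gamma},\qquad \omega=q^2,\qquad [a]=\frac{\sin a\gamma}{\sin\gamma},\qquad \tau=[2].
$$

The $q$ of [6] is our $-q$. Let $V$ be the vector representation of $U_q(\mathfrak{sl}(k))$ and $\Lambda^a$ its exterior powers, so that $\Lambda^k\simeq\mathbb C$ and $(\Lambda^a)^*\simeq\Lambda^{k-a}$. The Hecke generator $e_i$ acts on the factors $i,i+1$ of a tensor power of $V$ as $\tau$ times the projector onto $\Lambda^2$.

A *web* is a diagram in a disk, whose edges are oriented bundles of at most $k$ antisymmetrized strands. The number of strands is the *multiplicity* of the edge. Bundles may merge or split, and $k$ strands may start or end together at a determinant vertex. A web defines a morphism of $U_q(\mathfrak{sl}(k))$-modules up to a nonzero factor [8]. We allow crossings, and call a web *planar* if it has none.

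At our value of $q$, the category of tilting modules modulo negligible morphisms is the level one fusion category. Its simple objects are the $\Lambda^a$, $a\in\mathbb Z_k$, and $\Lambda^a\otimes\Lambda^b\simeq\Lambda^{a+b}$ [18]. The span of the webs with given legs therefore has a one-dimensional quotient. This gives a linear form $v$, defined up to scale and multiplicative under gluing. It obeys $v(Xe_i)=\tau\,v(X)$, so it is the covector of [6].

Each vertex, cup, cap and crossing has a one-sided inverse, because $[1],\dots,[k]$ are nonzero. It thus becomes an isomorphism in the quotient, and $v(X)\neq0$ for every web $X$.

*From now on, every web is normalized by $v(X)=1$.* All signs and framing factors then disappear, and a linear relation between webs in a small disk stays true inside any larger web.

Let $E=\mathrm{Hom}(V^{\otimes N},V)$, a space of dimension $k$. Its webs have an outgoing leg $u_0$ and incoming legs $u_1,\dots,u_N$, in counterclockwise order. For $1\le j\le k$, *arc $j$* is the part of the boundary between $u_j$ and $u_{j+1}$. Arc $0$ runs from $u_N$ to $u_1$ and contains $u_0$.

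For $0\le i<j\le N$ with $j-i\le k$, we define a web $T_{ij}\in E$ as follows. The legs $i+1,\dots,j$ merge into one bundle. One strand splits off this bundle and goes to $u_0$, passing over whatever it meets. The remaining $k$ strands end at a determinant vertex. We write $C_r=T_{r-1,r}$ and $T_j=T_{0j}$.

We shall use three properties.

**(P1)** Two webs are equal if they differ only inside a disk whose boundary is crossed by $k$ strands, all in the same direction. Here a bundle of $a$ strands may be counted as $k-a$ strands in the opposite direction.

**(P2)** For the appropriate one of the two mirror conventions for "over",

$$
\sum_{r=1}^N\omega^rC_r=0,\qquad (\omega^j-\omega^i)\,T_{ij}=\sum_{r=i+1}^j(\omega^r-\omega^{r-1})\,C_r .
\tag{2.1}
$$

**(P3)** The webs $T_1,\dots,T_k$ form a basis of $E$, and every planar web in $E$ is a convex combination of them.

Property (P1) holds because $V^{\otimes k}$ has only one invariant.

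To prove (P2), write $C_r=C_{r+1}g_r$, where $g_r$ is a normalized crossing. It acts as $1$ on $\Lambda^2$ and as $-\omega^{\pm1}$ on the symmetric square, and we choose the convention that gives $-\omega$. Then $h_r=\omega^{-1}g_r$ obeys $(h_r-\omega^{-1})(h_r+1)=0$.

Let $A_{ij}$ be the sum of the Hecke elements $h_\sigma$ over all permutations $\sigma$ of the strands $i+1,\dots,j$. It is a nonzero multiple of the antisymmetrizer if $j-i\le k$. It vanishes if $j-i=N$, which is the relation $Y_k=0$ of [6]. The coset decomposition reads

$$
A_{ij}=A_{i,j-1}\sum_{r=i+1}^j h_{j-1}h_{j-2}\cdots h_r .
$$

Since $C_j$ is antisymmetric in the strands $i+1,\dots,j-1$, we find that $C_jA_{ij}$ is a nonzero multiple of $\sum_{r=i+1}^j\omega^rC_r$. For $j-i=N$ this gives the first identity. For $j-i\le k$ it gives the second, the constant being fixed by applying $v$.

For the first part of (P3), note that $T_j(e_i-\tau)=0$ when $i\ne j$. Moreover $T_j(e_j-\tau)\neq0$, since otherwise $T_j$ would be antisymmetric in $N$ strands, hence zero. The $T_j$ are therefore independent.

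### 2.2. Positivity

We now prove the second part of (P3). For illustration, when $k=3$ the normalized form of Kuperberg's rules [7] says: erase each loop, collapse each digon, and resolve each square in one of its two ways with probability $\frac12$. For general $k$ we use Kazhdan–Lusztig bases instead.

Let $E_n$ be the space of invariant linear forms on $V^{\otimes kn}$. For generic $q$ it is the irreducible Hecke module of rectangular shape, and we give it the basis of a Kazhdan–Lusztig cell. We need two known facts.

(i) Each $e_i$ either multiplies a basis vector by $\tau$, or sends it to a nonnegative integer combination of basis vectors that it multiplies by $\tau$ [19].

(ii) Under a parabolic subalgebra, a cell splits into cells of that subalgebra [20]. Two cells of a symmetric group that afford the same representation have the same matrices, up to a reordering of the basis [19].

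By (ii) and Schur's lemma, an isomorphism between two irreducible modules of this kind is a scalar times a bijection of their bases. We apply this twice.

First, $E_n$ stays irreducible when we omit its first or its last generator, and the cyclic rotation of the legs intertwines these two restrictions. Rotation therefore permutes the basis up to a common scalar (compare [21]). This scalar is a root of unity, as rotation has finite order.

Second, the subspace $\det\otimes E_{n-1}$ is the one on which $e_1,\dots,e_{k-1}$ act as $\tau$. By (i) it is spanned by basis vectors, and it is irreducible under the generators acting on the remaining legs. We may thus scale the bases so that $X\mapsto\det\otimes X$ sends basis vectors to basis vectors.

Now sweep a planar web by a growing curve, reversing the bundles that cross the curve outwards. This builds the web from the empty one by three operations:

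(a) insert $k$ consecutive legs that end at a determinant vertex;

(b) apply an antisymmetrizer to $a\le k$ consecutive legs;

(c) feed $k$ consecutive legs from a determinant vertex.

Up to a scalar, (a) sends basis vectors to basis vectors, and (c) is (b) followed by the inverse of (a). Only $[1],\dots,[k]$ are ever inverted, so the matrices of these operations can be specialized to our value of $q$.

At this value, the Hecke algebra on $a\le k$ strands is semisimple, and the $e_i/\tau$ are orthogonal projections in its seminormal representations [22]. The powers of their product converge to the projection onto their common fixed space, which is the antisymmetrizer. By (i), the matrix of (b) is therefore nonnegative. Hence every planar web has nonnegative coordinates, up to a common factor.

Finally, reversing $u_0$ identifies $E$ with the subspace of $E_2$ that is antisymmetric in the last $k-1$ legs. It is spanned by basis vectors $t_1,\dots,t_k$. By (ii), these form the cell of hook shape for $e_1,\dots,e_k$:

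$$
t_je_i=\tau t_j\quad(i\ne j),\qquad t_je_j=t_{j-1}+t_{j+1},\qquad t_0=t_N=0 .
$$

The vector $t_1$ is a product of two determinants, so this recursion shows that all the $t_j$ specialize. Each $t_j$ has the antisymmetries of $T_j$, hence is a multiple of it. Applying $v$ to the recursion gives $t_j=[j]\,v(t_1)\,T_j$. As $[j]>0$, (P3) follows.

### 2.3. The graph

We draw the honeycomb lattice as a brick wall. Each site $(x,y)\in\mathbb Z^2$ carries a white vertex $w(x,y)$ and, slightly to its right, a black vertex $b(x,y)$. In counterclockwise order, the three edges of $w(x,y)$ are

$$
\mathrm r\ \text{ to } b(x,y),\qquad \mathrm l\ \text{ to } b(x-1,y),\qquad \mathrm d\ \text{ to } b(x+1,y-1).
$$

They have multiplicities $k-1,1,1$ and are oriented from black to white. The vertex $b(x,y)$ has the *label* $s(b)=x$.

Let $D$ be a simple polygon with horizontal and vertical sides and with corners in $\mathbb Z\times(\mathbb Z+\frac12)$, traversed counterclockwise. Its vertical sides are rising or falling *walls*. Its horizontal sides are *floors* if they point right, and *ceilings* if they point left. We call $D$ *admissible* if the following holds.

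**(D1)** Exactly $N$ floors, called *steps*, have length $1$, and each lies between two rising walls. The other horizontal sides have lengths divisible by $N$. Nonconsecutive sides are at distance at least $N$, except for the two walls adjoining a step.

**(D2)** A site $u_0$ is marked on a rising wall, at distance more than $1$ from its ends. When the boundary is followed from $u_0$, the total turning on each ceiling is $\pi/2$ or $5\pi/2$.

We take $u_0=(0,y_0)$ and call the steps $u_1,\dots,u_N$. The walls of arc $j$ then have abscissa $x\equiv j \pmod N$. We call the columns $x\equiv j$ the *posts* of that arc.

The graph $G$ is induced by the vertices of all sites strictly inside $D$, with two modifications.

- If $(x,y+\frac12)$ lies on a ceiling, ends included, and $x$ is a post, we remove $b(x,y)$.
- Let $y$ be the row just below a floor other than a step. Between any two consecutive posts $p,p+N$ of that floor we add a *chain*, made of $b(p+i,y)$ for $1\le i\le k$ and $w(p+i,y)$ for $2\le i\le k$. The edges $\mathrm r,\mathrm l,\mathrm d$ of $w(p+i,y)$ receive the multiplicities $i-1,\,N-i,\,1$. The black end of its edge $\mathrm d$ receives the label $p$.

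An edge whose white end is in $G$ and whose black end is not is an *exit*. If the edges of $G$ at a black vertex have total multiplicity less than $N$, we complete them to $N$ by outgoing *loose strands*. These point along the missing edges, or downwards in a chain. The loose strand of $b_0=b(-1,y_0)$ is the leg $u_0$. We also set $w_0=w(-1,y_0)$.

We close everything by a *boundary line*, which runs counterclockwise around $G$ from just after $u_0$ to just before it. It receives all other loose strands, and at each step it receives one leg $u_j$ from outside. It feeds all the exits. Its multiplicity is the net number $m$ of strands received so far, reduced modulo $k$ to lie between $0$ and $k$. We pass between $0$ and $k$ by a determinant vertex when needed.

We also need an auxiliary plane graph $\widehat G$. It is obtained by attaching the exits of arc $j$ to one new black vertex $\hat b_j$ of label $j$, and by joining consecutive vertices $\hat b_j$ through a bivalent white vertex at each step.

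The construction has the following properties.

**(G1)** At each white vertex of $G$, let $a_1,a_2,a_3$ be the multiplicities and $s_1,s_2,s_3$ the neighboring labels, in counterclockwise order. The $a_i$ are positive with sum $N$, and $a_1\equiv s_2-s_3 \pmod N$, cyclically. The exits of arc $j$ have labels $\equiv j$.

**(G2)** Counterclockwise around each bounded face of $\widehat G$, the labels increase strictly and make exactly one turn around $\mathbb Z_N$.

**(G3)** Each exit simply splits off the boundary line, which ends with multiplicity $0$. The graph $G$ has as many white as black vertices.

Property (G1) is immediate. The bounded faces of $G$ are hexagons with labels $x,x+1,x+2$. Each other bounded face of $\widehat G$ lies between two consecutive exits, and these faces are listed in Table I. The labels are given in the order met along $\partial D$, which is clockwise around the face. In each row they decrease from $0$ back to $0$ through exactly one period, which proves (G2).

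| position of the face | exits | labels | strands received |
|---|---|---|---|
| rising wall, or right end of a chain | d, d | $-1,-2$ | $1$ |
| inside a chain | d, d | $i$ | $1$ |
| left end of a chain, after a floor or rising wall | d, d | $-1,1$ | $1$ |
| step (the label $1$ is that of $\hat b_{j+1}$) | d, d | $-1,1$ | $1$ (the leg) |
| floor to falling wall | d, l | $-1,1$ | $0$ |
| falling wall | l, l | $2,1$ | $1$ |
| falling wall to floor | l, d | $2,1$ | $2$ |
| rising wall to ceiling | d, l | $-1,\dots,-k$ | $k+1$ |
| below a removed vertex | l, r | $2,1$ | $0$ |
| ceiling | r, l | $-1,\dots,-k$ | $k$ |
| ceiling to rising wall | r, d | $-1,-2$ | $0$ |

**Table I:** The boundary faces on arc $j$. Labels are taken modulo $N$, after subtracting $j$.

To prove (G3), we follow $m$ through the table. Exits of types d and l remove one strand, and those of type r remove $k-1$. Just before an exit we find, by induction:

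- $m=nN$ for type d, where the total turning is $2\pi n$ or $2\pi n-\frac\pi2$;
- $m=nN+k$ for type l and $m=nN+k-1$ for type r, where the total turning is $2\pi n+\frac\pi2$ or $2\pi n+\pi$.

A single strand can always be split off the line. Before an exit of type r we have $m\equiv k-1+n\pmod k$, with $n\in\{0,1\}$ by (D2). The line then carries $k-1$ or $k$ strands, which is enough.

The last exit has type d and $n=1$, so the line ends with $m=k$. Since $N$ legs enter and only $u_0$ leaves, the number of loose strands equals the total multiplicity of the exits. Every vertex carries $N$ strands, so the two colors are equinumerous.

### 2.4. The model

Let $M$ be a dimer covering of $G$; we shall see that one exists. Remove one strand from each edge of $M$. Every vertex of $G$ is left with $k$ strands, and we obtain a planar web $X(M)\in E$. We take

$$
\mathbb P(M)\ \propto\ \prod_{e\in M}[a_e],
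\tag{2.2}
$$

where $a_e$ is the multiplicity of $e$. Given $M$, we choose $J=j$ with probability equal to the coefficient of $T_j$ in $X(M)$. This makes sense by (P3), and gives

$$
\mathbb E\,X(M)=\sum_{j=1}^k\mathbb P(J=j)\,T_j .
\tag{2.3}
$$

The weights have a simple meaning in the bulk. A dimer on an edge of multiplicity $k-1$ leaves there the tile $e_i/\tau$, which the weight $[k-1]=\tau$ turns into $e_i$. Without a dimer, that edge lets a single strand through. We are thus summing products of Hecke generators with unit coefficients, and weighting them by $v$ as in [6].

## 3. Exact solution in finite size

### 3.1. A Dirichlet problem

In the notation of (G1), set $K_{wb_1}=\sin\gamma(s_2-s_3)$, cyclically, and $\eta_b=e^{i\gamma s(b)}$. Then $|K_e|=\sin\gamma a_e$, and direct substitution gives

$$
\big(K_{wb_1}\eta_{b_1},\ K_{wb_2}\eta_{b_2},\ K_{wb_3}\eta_{b_3}\big)\ \propto\ \big(\omega^{a_1}-1,\ \ \omega^{a_1+a_2}-\omega^{a_1},\ \ 1-\omega^{a_1+a_2}\big).
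\tag{3.1}
$$

In particular, these three numbers sum to zero.

We write $K$ for the square matrix indexed by the vertices of $G$. Its entries are negative on edges of type r and positive on the others, except that both signs are reversed at a white vertex of a chain. The product around each hexagon is therefore positive. By Kasteleyn's theorem [23], all terms of $\det K$ have the same sign, and they are proportional to the weights (2.2).

Fix real numbers $c_1,\dots,c_k$, put $c_0=0$, and consider the lines

$$
L_j=\{p\in\mathbb C:\ \mathrm{Im}(e^{i\gamma j}p)=c_j\},\qquad L_N=L_0=\mathbb R .
$$

Their successive intersections are denoted by $p_r=L_{r-1}\cap L_r$. A real value $f(b)$ at a black vertex likewise defines a line $\ell_b=\{\mathrm{Im}(\eta_bp)=f(b)\}$.

At the black end of an exit of arc $j$ we impose $\ell_b=L_j$, that is, $f(b)=(-1)^{(s(b)-j)/N}c_j$. At the black vertices of $G$ we look for values such that

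$$
\sum_{b\sim w}K_{wb}f(b)=0\qquad\text{for all white } w\in G .
\tag{3.2}
$$

By (3.1), this says that the three lines around $w$ meet at a point, which we call $\varphi(w)$. The bivalent white vertices of $\widehat G$ are sent to the points $p_r$.

Consider a solution and a bounded face of $\widehat G$, with lines $\ell_0,\dots,\ell_n$ in counterclockwise order. The images of its white vertices form a closed polygon with sides along these lines. As a cycle, this polygon is the sum of the triangles cut out by $(\ell_0,\ell_i,\ell_{i+1})$ for $1\le i<n$.

By (G2), such a triangle has labels $s<s'<s''<s+N$. Its sides are a common real multiple of

$$
\sin\gamma(s''-s')\,e^{-i\gamma s},\qquad -\sin\gamma(s''-s)\,e^{-i\gamma s'},\qquad \sin\gamma(s'-s)\,e^{-i\gamma s''}.
$$

It is therefore either a point or positively oriented, with angles that are multiples of $\gamma$. The triangles of a face number fewer than $N$, consecutive ones share a vertex, and together they contain all vertices of the polygon.

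Let $\mathcal G$ be the graph that joins white vertices consecutive on a bounded face of $\widehat G$. It divides a disk into cells, one for each such face and one for each black vertex of $G$. Every edge borders a face cell. The boundary of a black cell is mapped into a line, and arc $j$ of the outer boundary is mapped into $L_j$.

Adding signed areas, we see that the total area of the triangles equals the signed area of the polygon $p_1\cdots p_N$. If $d(F)$ is the diameter of the image of a face $F$, this gives

$$
\sum_F d(F)^2\le C_k\,\max_jc_j^2 ,
\tag{3.3}
$$

with a constant depending only on $k$.

When all $c_j$ vanish, (3.3) forces $\varphi=0$, hence $f=0$. So $K$ is invertible. Dimer coverings therefore exist, and (3.2) always has a unique solution.

The same argument yields a maximum principle.

**(M)** Let a simple closed path of $\mathcal G$ have its vertices mapped into a closed convex set $Q$. Allow as exceptions the inner vertices of some subpaths, each running along the outer boundary within one arc. Then all vertices on or inside the path are mapped into $Q$.

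Indeed, the image of an exceptional subpath lies in a line, so it may be replaced by a segment without changing winding numbers off that line. The winding number thus vanishes almost everywhere outside $Q$. As all triangles count positively, each enclosed face is mapped either into $Q$ or to a point. Hence any edge inside the path, or on an exceptional subpath, has both ends mapped into $Q$ or both mapped to the same point. Such edges connect every vertex in question to a nonexceptional vertex of the path, and (M) follows.

In particular, $\varphi$ takes its values in the convex hull of $p_1,\dots,p_N$.

### 3.2. The observable

Write $L_j=\{\omega^jp-\bar p=\zeta_j\}$, with $\zeta_j=2ic_je^{i\gamma j}$ and $\zeta_0=\zeta_N=0$. Then $L_i\cap L_j=(\zeta_j-\zeta_i)/(\omega^j-\omega^i)$. By telescoping, these points obey the same relations (2.1) as the webs $T_{ij}$. By (P2) and (P3), $C_1,\dots,C_k$ is a basis of $E$. There is consequently a linear form $\Phi$ on $E$ such that

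$$
\Phi(T_{ij})=L_i\cap L_j .
\tag{3.4}
$$

For a white vertex $w$, let $\mathcal M_w$ be the set of dimer coverings of $G\setminus\{w,b_0\}$. We give $M\in\mathcal M_w$ the weight $\mathrm{wt}(M)=\pm\prod_{e\in M}K_e$, with the sign of the bijection obtained by adding $w\mapsto b_0$. The sum of these weights is a cofactor:

$$
\sum_{M\in\mathcal M_w}\mathrm{wt}(M)=\det K\cdot K^{-1}_{b_0w}.
\tag{3.5}
$$

Remove one strand from each edge of $M$, and erase the loose strand at $b_0$. All vertices of $G$ now carry $k$ strands, except $w$, which carries $k+1$. Given an edge or exit $e$ at $w$, detach one of its strands from $w$ and lead it to $u_0$ above the rest of the web. The normalized result $X(M,e)\in E$ does not depend on the route taken. We set

$$
H(e)=\sum_{M\in\mathcal M_w}\mathrm{wt}(M)\,\Phi\big(X(M,e)\big).
$$

This observable satisfies three relations:

$$
\sum_{b\sim w}K_{wb}\,\eta_b\,H(wb)=0\qquad\text{for white }w\in G,
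\tag{3.6a}
$$

$$
\sum_{w\sim b}K_{wb}\,H(wb)=\delta_{b,b_0}\det K\cdot\mathbb E\,\Phi\big(X(M)\big)\qquad\text{for black }b\in G,
\tag{3.6b}
$$

$$
\mathrm{Im}\big(\eta_bH(wb)\big)=f(b)\,\det K\cdot K^{-1}_{b_0w}\qquad\text{for each exit }wb .
\tag{3.6c}
$$

To prove (3.6a), fix $M$ and apply the first identity of (2.1) in a small disk around $w$. The strands of a given edge $e$ all produce the same web $X(M,e)$. The sums of $\omega^r$ over the three edges are proportional to the three numbers (3.1), and the relation follows.

For (3.6b), let first $b\ne b_0$. A covering $M\in\mathcal M_w$ contains a dimer $w'b$. Replacing it by $wb$ gives $M'\in\mathcal M_{w'}$, and this operation is an involution on the terms of the sum. The two bijections differ by a transposition, so $K_{wb}\,\mathrm{wt}(M)=-K_{w'b}\,\mathrm{wt}(M')$. Moreover $X(M,wb)=X(M',w'b)$, by (P1) applied around $b$. The terms therefore cancel in pairs.

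For $b=b_0$, adding the edge $wb_0$ to $M$ gives a dimer covering $M'$ of $G$, and each covering arises once. Its term in $\det K$ is $K_{wb_0}\mathrm{wt}(M)$, and $X(M,wb_0)=X(M')$ by (P1). This completes the proof of (3.6b).

For (3.6c), let $e$ be an exit of multiplicity $a$ on arc $j$. By (G3), it splits off the boundary line at a place where the line has some multiplicity $\mu$ with $a\le\mu\le k$. Near this junction, $X(M,e)$ has $\mu$ incoming strands and $(\mu-a)+(a-1)+1$ outgoing ones. By (P1), we may let the detached strand leave from the outer side of the line.

Thus $X(M,e)$ is a *planar* web with its outgoing leg on arc $j$, this leg being then prolonged to $u_0$ above the others. We apply (P3) with the legs cyclically relabeled. In each of the resulting trees, (P1) lets the outgoing strand leave from either of the two groups of legs. After prolongation, each tree is therefore some $T_{ij}$ or $T_{ji}$. By (3.4), we get $\Phi(X(M,e))\in L_j=\ell_b$ for every $M$. The weights are real, so (3.5) gives (3.6c).

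### 3.3. The connection probabilities

Sum (3.6a) over all white vertices, and group the terms by their black ends. By (3.6b),

$$
\eta_{b_0}\det K\cdot\mathbb E\,\Phi(X(M))+\sum_{\text{exits }wb}K_{wb}\,\eta_bH(wb)=0 .
$$

The values of $H$ on the exits are unknown, but (3.6c) determines the imaginary part of each term. Together with (3.2), this gives

$$
\mathrm{Im}\big(\eta_{b_0}\,\mathbb E\,\Phi(X(M))\big)=-\sum_{\text{exits }wb}K^{-1}_{b_0w}K_{wb}f(b)=f(b_0).
$$

So $\mathbb E\,\Phi(X(M))$ lies on $\ell_{b_0}$. By (2.3) it also lies on $L_0$, since $\Phi(T_j)=c_j/\sin j\gamma$. These two lines meet only at $\varphi(w_0)$. We have proved that, *for every admissible polygon and all real $c_1,\dots,c_k$,*

$$
\sum_{j=1}^k\mathbb P(J=j)\,\frac{c_j}{\sin j\gamma}=\varphi(w_0).
\tag{3.7}
$$

Since $f(b_0)=-\varphi(w_0)\sin\gamma$, an equivalent form is

$$
\mathbb P(J=j)=[j]\sum_{\text{exits }wb\text{ of arc }j}(-1)^{(s(b)-j)/N}\,K^{-1}_{b_0w}K_{wb}.
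\tag{3.8}
$$

For illustration, take $k=3$ and let $G$ be a single hexagon. Its black vertices, starting from $b_0$, have labels $3,4,6$, and the exits that follow them have labels $1,3,0$. In each boundary face the loose strands join the line before the legs. This graph does not come from a polygon, but it satisfies (G1)–(G3) and the proof applies.

There are two dimer coverings, of weights $1$ and $2$. The first gives $T_3$. The second gives a web with one square face, equal to $\frac12(T_1+T_3)$. Hence $\mathbb P(J=3)=\frac23$. On the other side of (3.7), let $L_1$ pass through $0$ and $L_3$ through $1$. Starting from $p=\varphi(w_0)$ and following the three lines $\ell_b$, we reach $\frac p2(1-i)$, then $1-\frac p2(1+i)$, then $1-\frac p2$. The last point must be $p$, so $p=\frac23$ as well.

## 4. Cardy formulas

### 4.1. The scaling limit

We embed the lattice with mesh $\delta$, up to a translation, by

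$$
(x,y)\ \mapsto\ \delta\,\big(xe^{i\gamma}+2iy\sin\gamma\big).
$$

The precise form of our main result is the following.

*Let $D_\delta$ be admissible polygons whose boundaries converge uniformly, as parametrized curves, to the boundary of a Jordan domain $\Omega$. Assume that the marked points converge to $u_0,\dots,u_N$, where $u_1,\dots,u_N$ differ from $u_0$ and are not all equal. Let $x_1\le\dots\le x_N$ be their images under a conformal map from $\Omega$ to the upper half-plane that sends $u_0$ to $\infty$. Then (1.1) holds as $\delta\to0$, for $j=1,\dots,k$.*

Every Jordan domain that meets each vertical line in an interval, in particular every bounded convex domain, is such a limit with arbitrary marked points. It suffices to take staircase approximations with the same property, with a small tooth near each marked point to provide a rising wall, and to insert the steps in these walls. All ceilings then lie on the upper boundary, which gives (D2).

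To prove the result, fix $c_1,\dots,c_k$ and let $\varphi_\delta$ be the map of Sect. 3.1. By (M), it is bounded uniformly in $\delta$. The cells of $\mathcal G$ have diameter $O(\delta)$, and they fill $D_\delta$ up to a displacement $O(\delta)$.

We first show equicontinuity near any $z\in\overline\Omega\setminus\{u_1,\dots,u_N\}$. Let $S(\rho)$ be the sum of $d(F)$ over the faces within distance $A\delta$ of the circle of radius $\rho$ around $z$, with $A$ a large constant. There are $O(\rho/\delta)$ such faces, and each face is counted for a set of radii of length $O(\delta)$. For $0<r<R$ and small $\delta$, the Cauchy–Schwarz inequality and (3.3) give

$$
\int_r^R S(\rho)^2\,\frac{d\rho}{\rho}\le C,
$$

with $C$ independent of $r,R,\delta$. Hence some $\rho\in(r,R)$ has $S(\rho)^2\le C/\log(R/r)$.

If $z\in\Omega$ and $R$ is small, we follow this circle by a simple closed path of $\mathcal G$. Its image has diameter at most $NS(\rho)$. By (M), the same bound holds for the oscillation of $\varphi_\delta$ near $z$.

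If $z\in\partial\Omega$, we use that the $D_\delta$ are uniformly locally connected, since their boundaries converge uniformly to a Jordan curve. For small $R$, one arc of the circle therefore cuts off all points of $D_\delta$ within some distance $r'>0$ of $z$, with $r'$ independent of $\delta$. The piece of boundary that it cuts off contains no step. We follow this crosscut by a path of $\mathcal G$ and close it along the outer boundary. Then (M) gives the same bound on the oscillation.

As $R/r$ is arbitrary, equicontinuity follows. Any sequence $\delta\to0$ thus has a subsequence along which $\varphi_\delta$ converges, locally uniformly on $\overline\Omega\setminus\{u_1,\dots,u_N\}$, to a bounded continuous function $\varphi$. On arc $j$, this function takes values in $L_j$.

Next we show that $\varphi$ is holomorphic. A bulk hexagon has white vertices at the sites $(x,y)$, $(x+1,y)$, $(x+2,y-1)$, that is, at points $z$, $z+\delta e^{i\gamma}$, $z+\delta\tau$. The sides of the image triangle are parallel to the corresponding sides of this triangle, rotated by $-\gamma(x+1)$. Therefore

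$$
\frac{\varphi_\delta(z+\delta e^{i\gamma})-\varphi_\delta(z)}{\delta e^{i\gamma}}=\frac{\varphi_\delta(z+\delta\tau)-\varphi_\delta(z)}{\delta\tau}.
\tag{4.1}
$$

Summation by parts against a test function gives $\bar\partial\varphi=0$ in the sense of distributions, as required.

It remains to compute $\varphi(u_0)$. Transport $\varphi$ to the upper half-plane, and set

$$
g(z)=\prod_{r=1}^N(z-x_r)^{-1/N},
$$

with $g(z)\sim1/z$ at infinity. Outside $[x_1,x_N]$, both $g$ and $\varphi$ are real on the real axis. On $(x_j,x_{j+1})$ we have $g=-e^{i\gamma j}|g|$, so that $\mathrm{Im}(\varphi g)=-c_j|g|$.

We integrate $\varphi g$ around a large half-disk. The singularities are integrable because the $x_r$ are not all equal, and the half-circle contributes $i\pi\varphi(\infty)$ in the limit. The imaginary part of Cauchy's theorem reads

$$
\varphi(\infty)=\frac1\pi\sum_{j=1}^kc_j\int_{x_j}^{x_{j+1}}|g(t)|\,dt .
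\tag{4.2}
$$

This value does not depend on the subsequence, so it is the limit of $\varphi_\delta(w_0)$. Comparing the coefficients of $c_j$ in (3.7) and (4.2) proves (1.1).

### 4.2. Crossing probabilities and Carleson triangles

Let the incoming legs converge in three groups of sizes $a,b,c$, with $a+b+c=N$, to the points $0,\xi,1$. Only $J=a$ and $J=a+b$ keep a positive probability. The substitution $t=\xi s$ in (1.1) gives Euler's integral for $\xi^{c/N}\,{}_2F_1(\frac cN,1-\frac aN;1+\frac cN;\xi)$, and hence

$$
\mathbb P(J=a)\ \longrightarrow\ \frac{\Gamma\big(\frac{a+c}N\big)}{\Gamma\big(\frac aN\big)\Gamma\big(\frac cN\big)}\int_0^\xi t^{\frac cN-1}(1-t)^{\frac aN-1}\,dt .
\tag{4.3}
$$

This is the Schwarz–Christoffel map onto a triangle with angles $c\gamma$, $a\gamma$, $b\gamma$. Carleson's observation that Cardy's formula is linear in an equilateral triangle thus extends to every triangle whose angles are multiples of $\pi/(k+1)$.

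Now take $(a,b,c)=(1,k-1,1)$, and fuse the middle group into a single leg $\Lambda^{k-1}\simeq V^*$. The four legs alternate in orientation, and $T_1$, $T_k$ become their two planar pairings. By (P3) and antisymmetry, every planar web with these four legs is a convex combination of the two. Eq. (4.3) shows that $u_0$ is paired with $u_1$ with limiting probability (1.2).

For illustration, let $k=3$, and let $\Omega$ be a right isosceles triangle. Place $u_0$ at the right angle and $u_1,u_4$ at the ends of the hypotenuse. Place the fused leg on the hypotenuse, a fraction $\theta$ of the way from $u_1$. Draw the random trivalent web, and reduce it by erasing loops, collapsing digons and tossing a fair coin at each square. The probability that $u_0$ ends up joined to $u_1$ tends to $\theta$.

These results agree with what conformal field theory suggests. For the algebra $W_k$ at $c=0$, the Kac formula assigns to a highest weight $\lambda$ the dimension

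$$
h_\lambda=\frac{k(\lambda,\lambda)-2(\lambda,\varrho)}{2(k+1)},
$$

where $\varrho$ is the Weyl vector. It vanishes on the fundamental weights $\varpi_a$, and equals $(k-a)/(k+1)$ on $\varpi_1+\varpi_a$. The latter is exactly the exponent with which (1.1) vanishes when two adjacent groups with $a+1$ legs in total come together. The adjoint representation gives the crossing exponent $1/(k+1)$.

## 5. Conclusion

We have shown that fully packed webs at the generalized Razumov–Stroganov point have conformally invariant connection probabilities in every rank. Both algebraic features of [6] enter directly. The covector $v$ turns webs into probability distributions. The vanishing of the antisymmetrizer on $k+1$ strands becomes, after normalization by $v$, the discrete Cauchy–Riemann relation (2.1).

Several questions remain open. Condition (D2) was used only for the exits of multiplicity $k-1$, and a different treatment of the ceilings might remove it. With more than $k+2$ legs, our identity no longer determines all the connection probabilities, which should be general $W_k$ conformal blocks.

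We also expect (1.1) to hold for the IRF models of [5,6] without vacancies, and for the domain walls of independent uniform $\mathbb Z_k$ spins, viewed as webs as in [9]. Our proof uses the dimers in an essential way and does not cover these cases.

Finally, (1.2) is also the boundary hitting law of $\mathrm{SLE}_\kappa$ with $\kappa=4(k+1)/k$, whose relation to isosceles triangles was noted by Dubédat [24]. We do not know whether such a curve can be extracted from the random web.
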